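\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Kosterlitz-Thouless bound]{The Kosterlitz-Thouless Bound for the Two-Dimensional \\ Bose Gas at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

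\begin{abstract}
We prove that a two-dimensional continuum Bose gas has zero superfluid density in the thermodynamic limit whenever its phase space density $\rho\lambda^2$ is below $4$, the universal value predicted by Nelson and Kosterlitz. The interaction is any smooth repulsive potential of finite range. Its strength is arbitrary, and the gas need not be dilute. The proof turns the competition between the energy and the entropy of vortices into a computation with subcritical multiplicative chaos, which is carried out in the exact Gibbs state.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda=\R^2/L\Z^2$. We study bosons on $\Lambda$ in the grand canonical ensemble, with inverse temperature $\beta$ and chemical potential $\mu$. In units where $\hbar=2m=1$, the thermal wavelength is $\lambda=\sqrt{4\pi\beta}$. To detect superfluidity, one twists the boundary conditions by an angle $\theta\in\R^2$. On the symmetric subspace of $L^2(\Lambda^N)$, this gives the Hamiltonian
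\begin{equation}\label{eq:ham}
H_N(\theta)=\sum_{j=1}^N\Big(-i\nabla_j+\frac{\theta}{L}\Big)^2+\sum_{j<k}v(x_j-x_k).
\end{equation}
Let $Z_L(\theta)=\sum_N e^{\beta\mu N}\tr e^{-\beta H_N(\theta)}$. As in \cite{FBJ,PC}, the superfluid density is
\begin{equation}\label{eq:rhos}
\rho_s(L)=-\frac1{2\beta}\,\partial_{\theta_1}^2\log Z_L(\theta)\Big|_{\theta=0}=\frac{\langle N\rangle}{L^2}-\frac{2\beta\langle P_1^2\rangle}{L^2},
\end{equation}
where $P$ is the total momentum. The potentials considered below are superstable, so that the pressure $p(\beta,\mu)$ exists as a limit over growing discs with Dirichlet conditions, and is finite and convex in $\mu$ \cite{Ru}. We define the density $\rho$ as its right derivative in $\mu$. If several phases coexist, $\rho$ is the density of the densest one.

Bogoliubov \cite{Bog} explained superfluidity through the phonon spectrum. This spectrum has been derived in the Gross-Pitaevskii limit in \cite{BBCS}, with a shorter proof in \cite{HST} and a two-dimensional version in \cite{CCS}. Superfluidity of the ground state in the same limit was shown in \cite{LSY}, and condensation of dilute three-dimensional hard spheres in the thermodynamic limit is the subject of the recent preprints \cite{OAI}.

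In two dimensions, the loss of superfluidity is attributed to excitations which Bogoliubov theory does not contain. Berezinskii \cite{Ber} and Kosterlitz and Thouless \cite{KT} identified them as vortices. A vortex has energy $2\pi\rho_s\log L$ and entropy $2\log L$, so free vortices should appear when $\pi\beta\rho_s<1$. Nelson and Kosterlitz \cite{NK} concluded that $\rho_s\lambda^2$ jumps from $4$ to $0$ at the transition, whatever the interaction, and this was observed in helium films \cite{BR}. Since $\rho_s\le\rho$, their argument predicts that no two-dimensional Bose gas is superfluid unless
\begin{equation}\label{eq:KT}
\rho\lambda^2\geq4,\qquad\text{that is,}\qquad k_BT\le\frac{\pi\hbar^2\rho}{2m}.
\end{equation}
Bounds of this form are used in physics to limit transition temperatures at strong coupling, with the Nelson-Kosterlitz relation as an input; see \cite{HVR}.

The mathematical theory of the transition mostly concerns classical lattice models. Its existence was proved in \cite{FS}, and a universal gap for the effective temperature of a class of height functions was obtained in \cite{La}. For the continuum Bose gas, the normal phase is controlled for $\mu<0$ \cite{Gi}. For dilute gases this leads to upper bounds on the critical temperature \cite{SU}, see also \cite{NNSS}, and the free energy of the dilute two-dimensional gas is studied in \cite{DMS}. These methods do not reach (\ref{eq:KT}), because at fixed $\rho\lambda^2$ the chemical potential can be made arbitrarily large by the choice of $v$. To our knowledge, (\ref{eq:KT}) has not been derived from (\ref{eq:ham}) outside of perturbative regimes. Our main result provides such a derivation.

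\begin{theorem}\label{thm:main}
Let $v\in C^2(\R^2)$ be even, non-negative and compactly supported, with $v(0)>0$. Let $\beta>0$ and $\mu\in\R$ be such that $\rho\lambda^2<4$. Then
\[
\lim_{L\to\infty}\rho_s(L)=0,\qquad\lim_{L\to\infty}\ \sup_{\theta\in\R^2}\big|\log Z_L(\theta)-\log Z_L(0)\big|=0 .
\]
\end{theorem}

{\it Remark.} There is no small parameter in the theorem, and no assumption on uniqueness of the Gibbs state or on decay of correlations. On the other hand, we do not prove the full Nelson-Kosterlitz relation, in which $\rho_s$ takes the place of $\rho$. Nor do we show that a superfluid phase exists, or that the constant $4$ cannot be improved. Hard cores are excluded, because we differentiate $v$ twice.

The proof works with the world lines of the particles, for which $\rho_s$ is proportional to the variance of the winding number. We cut the world lines at the times $0$ and $\beta/2$. The two halves are conditionally independent, which defines a positive scalar product on functionals of one half. To every vector field $A$ we associate such a functional $e_A$. For slowly varying fields, the scalar products of the $e_A$ are those of normalized exponentials of a Gaussian field, multiplied by a phase that records the flux of the world lines. If $A$ is the velocity field of a vortex pair, the flux is a multiple of $2\pi$ and the phase disappears. We then approximate a linear function of the Gaussian field by superpositions of vortex pairs. In the Gibbs state, the squared norm of the difference is the Gaussian one minus the variance of the winding number. Hence this variance is small. The approximation is possible when the multiplicative chaos \cite{Ka} formed by the vortices is subcritical, which is the condition $\rho\lambda^2<4$.

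Several ideas come from earlier work. The connection between the Kosterlitz-Thouless transition and the reconstruction of a field from its phase is due to Garban and Sep\'ulveda \cite{GS}. Recovering a Gaussian field from an average of dipoles over many scales is an idea of Aru and Junnila \cite{AJ}. To reach the whole subcritical range we remove thick points, as in \cite{Be}. Lemma \ref{lm:LZ} is a periodic version of an estimate of Lyons and Zheng \cite{LZ}, related to the complex rotations of \cite{MS}. In \cite{GS,AJ,Be} the field is Gaussian by definition. Here the Gaussian structure has to be extracted from a strongly interacting system. It fails at microscopic distances, and it must be controlled with small relative error over $\log L$ scales. We achieve this by placing the vortices in holes of the particle configuration, and by integrating one collective coordinate at each scale.

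\section{Path space formalism}

Let $\tau=\beta/2$. Brownian motion has generator $\Delta$. We define a probability measure $\bP$ on the following data: a number $N$, configurations $X,Y\in\Lambda^N$, permutations $\pi^\pm$, and paths $\omega_j^\pm:[0,\tau]\to\Lambda$ from $x_{\pi^\pm(j)}$ to $y_j$, which we call strands. With respect to $dX\,dY$ and the unnormalized Brownian bridge measures, its density is $Z_L(0)^{-1}e^{\beta\mu N}(N!)^{-2}e^{-U}$, where
\[
U=\sum_\pm\sum_{j<k}\int_0^\tau v\big(\omega^\pm_j(t)-\omega_k^\pm(t)\big)\,dt .
\]
Following $\omega^+$ forwards and then $\omega^-$ backwards gives a stationary $\beta$-periodic process $X_t$ of unordered configurations, with $X_0=X$ and $X_\tau=Y$. We set $N_t(f)=\sum_{x\in X_t}f(x)$ and $N_t(E)=N_t(\1_E)$. Conditional expectation and probability given $X$ are denoted by $\E_X$ and $\bP_X$. For a smooth, possibly complex, vector field $A$ we define the Stratonovich integrals
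\[
J^\pm(A)=\sum_j\int_0^\tau A(\omega_j^\pm)\circ d\omega_j^\pm,\qquad J=J^+-J^-,\qquad D=J^++J^- .
\]
Thus $J(A)$ is the circulation of $A$ along the closed world lines. With $A_0=(1/L,0)$, the integer $W_1=J(A_0)$ is the first component of their winding number $W\in\Z^2$. The Feynman-Kac-It\^o formula gives
\begin{equation}\label{eq:wind}
Z_L(\theta)/Z_L(0)=\E\cos(\theta\cdot W),\qquad\rho_s(L)=\E W_1^2/(2\beta).
\end{equation}

Given $X$ and $Y$, the families $\omega^+$ and $\omega^-$ are independent and have the same law. For square integrable functionals of one family, which do not depend on the labels, we therefore have
\begin{equation}\label{eq:RP}
\langle F,G\rangle:=\E\big[\overline{F(\omega^-)}\,G(\omega^+)\big],\qquad\langle F,F\rangle\ge0 .
\end{equation}

For a smooth symmetric function $\cV$ of the configuration, let $\bP^\cV$ be the probability measure proportional to $e^{-\int_0^\beta\cV(X_t)dt}\,\bP$. It corresponds to the Hamiltonian $H=H_N(0)-\mu N+\cV$.

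\begin{lemma}\label{lm:LZ}
Let $\mathbf A_t$ be smooth real vector fields on $\Lambda^N$, equivariant under permutations and piecewise constant in $t$. Then
\[
\E^\cV\exp\Big(\int_0^\beta\mathbf A_t\circ dX_t-\int_0^\beta|\mathbf A_t(X_t)|^2dt\Big)\le1 .
\]
\end{lemma}
\begin{proof}
On an interval where $\mathbf A_t$ is constant, the weight replaces the generator $-H$ by $-H+K$, with the skew-adjoint operator $K=2\mathbf A\cdot\nabla+\operatorname{div}\mathbf A$. By Trotter's formula and H\"older's inequality for Schatten norms, $\|e^{t(-H+K)}\|_{\beta/t}\le(\tr e^{-\beta H})^{t/\beta}$. H\"older's inequality for the product over the intervals proves the claim for each $N$.
\end{proof}

We record two consequences. Expanding to second order, we find for real $b$ that
\begin{equation}\label{eq:LZ2}
\E^\cV D(b)^2\le2\,\E^\cV\int_0^\beta N_t(|b|^2)\,dt .
\end{equation}
For a smooth symmetric function $G$, we take $\mathbf A=-2\nabla G$ on $[0,t]$, and zero afterwards. Averaging over $t$ with Jensen's inequality gives
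\begin{equation}\label{eq:LZ3}
\E^\cV\exp\Big(2G(X)-\frac2\beta\int_0^\beta G(X_t)\,dt-4\int_0^\beta|\nabla G(X_t)|^2dt\Big)\le1 .
\end{equation}

Next, we isolate the Gaussian variables. Lift $\omega_j^+$ and $\omega_j^-$ to $\R^2$ so that they end at the same point. Write this point as $\xi_j+\eta_j$, where $\xi_j$ is the midpoint of the two starting points, and decompose
\[
\omega_j^\pm(t)=\omega_j^{\pm,0}(t)+(t/\tau)\,\eta_j .
\]
Let $\cD$ be the $\sigma$-algebra generated by $X$, $\pi^\pm$ and the paths $\omega_j^{\pm,0}$. Given $\cD$, the vector $\eta\in\R^{2N}$ has density proportional to $e^{-|\eta|^2/(2\tau)-U(\eta)}$. For $\cD$-measurable $u\in\R^{2N}$, let $S(u)=u\cdot\eta/\tau+u\cdot\nabla U$. Integration by parts yields
\begin{equation}\label{eq:IBP}
\E[S(u)G\mid\cD]=\E[u\cdot\nabla G\mid\cD],\qquad\E[S(u)^2\mid\cD]=\frac{|u|^2}\tau+\E[U''(u,u)\mid\cD].
\end{equation}
Since $v$ depends only on relative positions,
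\begin{equation}\label{eq:Hess}
|U''(u,u)|\le C\sum_{j\sim k}|u_j-u_k|^2,
\end{equation}
where $j\sim k$ means that strands with these labels come within the range of $v$. For a real field $b$ we define $u(b)_j=b(\xi_j)$ and
\[
R(b)=D(b)-2\tau S(u(b)).
\]
This remainder is linear in $b$, and it will be small for slowly varying $b$.

We measure the size of a lifted path by
\[
|\omega|=1+\sup_t|\omega(t)-\omega(0)|+\sup_{\|f\|_{C^3}\le1}\Big|\int_0^\tau f\big(t,\omega(t)-\omega(0)\big)\circ d\omega\Big| .
\]
We use the standard fact \cite{FH} that these integrals can be defined pathwise for all $f$ at once, consistently with translations by smooth paths, and that $|\omega|$ has moments of all orders under Wiener measure. Put
\[
\fs_j^0=|\omega_j^{+,0}|+|\omega_j^{-,0}|,\qquad\fs_j=\fs_j^0+|\eta_j| .
\]
Then $\fs_j\le C\max_\pm|\omega_j^\pm|^4$, and both strands lie in the disc $B(\xi_j,2\fs_j)$. If $|\nabla^nA|\le C\ell^{-1-n}$ for $n\le5$ and some $\ell\geq1$, differentiation under the integral gives
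\begin{equation}\label{eq:grad}
\nabla_{\eta_j}\int_0^\tau A(\omega_j^\pm)\circ d\omega_j^\pm=A(\xi_j)+O(\ell^{-2}\fs_j^4).
\end{equation}

We can now describe the argument more precisely. Define the bilinear form and the functionals
\[
(A,B)=2\beta\sum_{x\in X}A(x)\cdot B(x),\qquad e^\pm_A=\exp\big(\pm2iJ^\pm(A)+\tfrac12(A,A)\big).
\]
We write $e_A$ for $e_A^+$, regarded as a functional of one family of strands. Then $\langle e_{\bar A},e_B\rangle=\E\,e_A^-e_B^+$, and
\[
e_A^-e_B^+=e^{(A,B)+iJ(A+B)}\;e^{iD(B-A)+\frac12(B-A,B-A)} .
\]
By (\ref{eq:Hess}), a slowly varying shift of $\eta$ hardly feels the interaction. By (\ref{eq:grad}), it changes $D$ and leaves $J$ almost unchanged. Hence $D(b)$ is nearly a Gaussian of variance $(b,b)$, independent of $J$, and we expect that
\begin{equation}\label{eq:heur}
\langle e_{\bar A},e_B\rangle\simeq\E\,e^{(A,B)+iJ(A+B)} .
\end{equation}
Suppose that $A_0$ is a superposition of vortex fields $a$, for which $e^{iJ(a)}=1$, and let $G$ be the same superposition of the functionals $(e_a-e_{-a})/2$. Let $I=2iJ^+(A_0)$, the derivative of $e_{hA_0}$ at $h=0$. If only the term linear in $(A,B)$ mattered in (\ref{eq:heur}), we would get
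\[
\langle G,G\rangle\simeq\langle I,G\rangle\simeq\E(A_0,A_0),\qquad\langle I,I\rangle\simeq\E(A_0,A_0)-\E W_1^2 .
\]
This would imply $0\le\langle I-G,I-G\rangle\simeq-\E W_1^2$. Sections \ref{sec:local} to \ref{sec:gauss} justify (\ref{eq:heur}), and the nonlinear terms are controlled in Section \ref{sec:pairs}. Constants $C,c>0$ may depend on $v,\beta,\mu$, but never on $L$.

\section{Local bounds}\label{sec:local}

We need estimates which are uniform over a class of perturbations. We call $\cV(X)=\sum_{x\in X}\phi(x)+\Phi(X)$ admissible with radius $M$ if
\begin{itemize}
\item $\phi\ge0$ is smooth and radial, with $|\nabla^n\phi(y)|\le(1+|y|)^{-n}$ for $n=1,2$;
\item $\Phi$ is smooth and depends only on the particles outside $B(0,M)$, its first and second partial derivatives are bounded by $1$, and $e^{\beta\|\Phi\|_\infty}\le M$.
\end{itemize}
Here $M$ is large and $L\ge10M$. If $\Phi=0$, we allow $M=\infty$. Removing $\Phi$ changes the expectation of a positive quantity at most by a factor $M^2$. Let
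\[
\Gamma(f)=\log\E^\cV\exp\Big(\frac1\beta\int_0^\beta N_t(f)\,dt\Big).
\]
This functional is convex and increasing, and $\Gamma(0)=0$.

\begin{lemma}\label{lm:number}
Let $\cV$ be admissible, $t\geq0$, $s\ge1$ and $B(y,s+1)\subset B(0,M/2)$. Then
\begin{equation}\label{eq:number}
\Gamma\big((t+\beta\phi)\1_{B(y,s)}\big)\le C_ts^2,\qquad\E^\cV e^{N_0(B(y,s))}\le e^{Cs^2}.
\end{equation}
Moreover, for $\rho_1>\rho$ and $\eps>0$, the event
\[
\cX=\big\{N_0(B(y,\ell))\le\rho_1\pi\ell^2\ \text{ for all }y\in\Lambda\text{ and }L^\eps\le\ell\le L/10\big\}
\]
satisfies $\bP(\cX)\to1$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Write $B_s=B(y,s)$, and let $Z^D_s(\mu')$ be the Dirichlet partition function of $B_s$ at chemical potential $\mu'$, without $\cV$. By superstability, $\log Z_s^D(\mu')\le C(\mu')s^2$. The same bound on the torus shows that the first estimate holds for $\Phi=0$ and $s\ge L/8$.

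Take $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ on $B_s$, $\chi_1=0$ outside $B_{s+w}$, and $\beta\sum_i|\nabla\chi_i|^2\le\vartheta:=C/w^2$. The second quantization of $f\mapsto(\chi_1f,\chi_2f)$ embeds Fock space isometrically into the tensor product of two Fock spaces \cite{Le}. We apply the IMS formula, drop the non-negative interaction between the two factors, and use the min-max principle. As long as $B_{s+w}\subset B(0,M)$ and $s+w\le L/4$, this gives
\begin{equation}\label{eq:rec}
\Gamma\big((t+\beta\phi)\1_{B_s}\big)\le\log Z^D_{s+w}\big(\mu+(t+\vartheta)/\beta\big)+\Gamma(\vartheta\1_{B_{s+w}}).
\end{equation}
In the last term, the Dirichlet partition function of $\Lambda\setminus B_s$ was bounded by that of $\Lambda$. Fix $w$ so that $\vartheta\le1/2$. By convexity, $\Gamma(\1_{B_s})\le Cs^2+\frac12\Gamma(\1_{B_{s+w}})$. If $\Phi=0$, we iterate until the radius exceeds $L/8$. In general, we iterate $\lfloor M/(2w)\rfloor$ times and bound the last term by $CM^2+2\log M$, using the case $\Phi=0$. With (\ref{eq:rec}), this proves the first estimate. By (\ref{eq:LZ3}) and the Cauchy-Schwarz inequality,
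\begin{equation}\label{eq:fixed}
\log\E^\cV e^{N_0(f)}\le\tfrac12\Gamma\big(2f+4\beta|\nabla f|^2\big),
\end{equation}
and the second estimate follows.

For $\cV=0$ we can subtract $\log Z^D_{s-R_0}(\mu)$ on the right of (\ref{eq:rec}), where $R_0$ is the range of $v$, because the Dirichlet systems in $B_{s-R_0}$ and $\Lambda\setminus B_s$ do not interact. The choice $w=\sqrt s$ gives
\[
\Gamma(t\1_{B_s})\le\beta\pi s^2\big[p(\beta,\mu+t/\beta)-p(\beta,\mu)\big]+o(s^2).
\]
Apply (\ref{eq:fixed}) with $f=t$ on $B_\ell$ and $f=0$ outside $B_{\ell+\sqrt\ell}$, for small $t>0$. For every $\rho'>\rho$ we obtain $\bP(N_0(B_\ell)>\rho'\pi\ell^2)\le Ce^{-c\ell^2}$, uniformly in $\ell\le L/9$. A union bound over a unit grid of centers and radii concludes the proof.
\end{proof}

The irregularity of the strands near $x$, at scale $\ell$, is measured by
\[
\Xi_\ell(x)=1+\max_j\frac{\fs_j}{(1+|\xi_j-x|/\ell)^{1/2}}+\sup_y\frac{\#\{j:|\xi_j-y|\le1\}}{1+|y-x|/\ell}.
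\]

\begin{lemma}\label{lm:Xi}
For admissible $\cV$, $1\le\ell\le\sqrt M$ and $p\ge1$, we have $\E^\cV\,\Xi_\ell(0)^p\le C_p\ell^2$.
\end{lemma}
\begin{proof}
Assume first that $\Phi=0$. Absorbing the factors $1/N!$ in $dX$ and $dY$, write the law of $(X,Y)$ as $\Psi(X,Y)^2dX\,dY$, where $\Psi$ is the normalized weight of one family of strands. Let $q(x,y)$ be the Brownian bridge measure of $\{|\omega|>s\}$. Deleting a strand lowers the potential energy. Hence the expected number of strands $\omega_j^+$ of size larger than $s$, from a unit square $Q$ to a unit square $Q'$, is at most
\[
e^{\tau\mu}\int dX\,dY\int_{Q\times Q'}dx\,dy\;q(x,y)\,\Psi(X,Y)\,\Psi(X\cup x,Y\cup y).
\]
By the Cauchy-Schwarz inequality, this is bounded by
\[
e^{\tau\mu}\,\|q\|_{L^2(Q\times Q')}\,\big(\E^\cV N_0(Q)N_\tau(Q')\big)^{1/2}.
\]
The last factor is bounded, by (\ref{eq:number}). Since $q$ is dominated by the heat kernel and $\int q(x,y)dy\le C_ns^{-2n}$, the sum over $Q'$ is at most $C_ns^{-n}$, for every $n$. The same holds for $\omega^-$.

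Now $\fs_j\le C\max_\pm|\omega_j^\pm|^4$, and $\xi_j$ lies within $2\fs_j$ of the starting points of both strands. Together with (\ref{eq:number}), it follows that $\max_{\xi_j\in Q}\fs_j$ and $\#\{j:\xi_j\in Q\}$ have bounded moments of all orders. Summing over $Q$ with the weights in $\Xi_\ell$ proves the claim for large $p$, and hence for all $p$.

For general $\Phi$, the same argument applies to strands of size at most $M/8$ which start in $B(0,M/4)$. For all other strands and squares we remove $\Phi$, at the cost of a factor $M^2$. This factor is absorbed either by the tail $s^{-n}$, with $s\ge M/8$, or by the weights in $\Xi_\ell$, since $M/\ell\ge\sqrt M$.
\end{proof}

We will use $\Xi=\Xi_\ell(x)$ as follows. If $\xi_j$ or a strand with label $j$ meets $B(x,8\ell)$, then $\fs_j\le C\Xi^2$, and $k\sim j$ implies $|\xi_k-\xi_j|\le C\Xi^2$. A unit disc within distance $C\Xi^2$ of $B(x,8\ell)$ contains at most $C\Xi^3$ midpoints. Suppose that $u_j=b(\xi_j)\1_E(\xi_j)$, where $E\subset B(x,8\ell)$ is bounded by a fixed number of circular arcs, and $|b|\le C/\ell$, $|\nabla b|\le C/\ell^2$ within distance $\ell/2$ of $E$. Up to powers of $\Xi$, the sum (\ref{eq:Hess}) has $\ell^2$ terms of size $\ell^{-4}$ inside $E$, and $\ell$ terms of size $\ell^{-2}$ across its boundary. Thus
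\begin{equation}\label{eq:Hess2}
|U''(u,u)|\le C\ell^{-1}\Xi^{c_0}.
\end{equation}
Here $c_0$ is an absolute constant, which we take large enough for all counting estimates of this kind.

Fix a smooth non-decreasing $\psi$ with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. The velocity field of a vortex at $x$, and its part at scale $\ell$, are
\[
\alpha_x(y)=\frac{(y-x)^\perp}{|y-x|^2},\qquad\alpha_{x,\ell}=(\psi_{x,\ell}-\psi_{x,2\ell})\,\alpha_x,\qquad\psi_{x,\ell}(y)=\psi(|y-x|/\ell).
\]

\begin{lemma}\label{lm:R}
Let $1\le\ell\le L$, and let $b$ be a real field supported in a disc of radius $8\ell$, with $|\nabla^nb|\le K\ell^{-1-n}$ for $n\le5$. Then $\E R(b)^2\le C_K\ell^{-3/4}$. For admissible $\cV$ and $\ell\le\min(\sqrt M,L/100)$, we also have $\E^\cV R(\alpha_{0,\ell})^2\le C\ell^{-3/4}$.
\end{lemma}
\begin{proof}
Let $u=u(b)$. Up to errors $O(\ell^{-1}\Xi^{c_0})$, we have $\int_0^\beta N_t(|b|^2)dt=2\tau|u|^2$, and $u\cdot\nabla D(b)=2|u|^2$ by (\ref{eq:grad}). From (\ref{eq:LZ2}), (\ref{eq:IBP}) and (\ref{eq:Hess2}) we obtain
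\begin{align*}
\E R(b)^2&=\E D(b)^2-4\tau\,\E\,u\cdot\nabla D(b)+4\tau^2\,\E S(u)^2\\
&\le(4\tau-8\tau+4\tau)\,\E|u|^2+C\ell^{-1}\E\,\Xi^{c_0}.
\end{align*}
Lemma \ref{lm:Xi}, with $p=8c_0$, gives $\E\,\Xi^{c_0}\le C\ell^{1/4}$.

Under $\bP^\cV$ we repeat the computation with $U+U_1$, where $U_1=\int_0^\beta\cV(X_t)dt$. It remains to check that $u\cdot\nabla U_1$ and $U_1''(u,u)$ are $O(\ell^{-1}\Xi^{c_0})$. If $\Xi\ge c\ell$, this follows from the bounds on the derivatives of $\cV$. Otherwise the strands with $u_j\ne0$ stay at a distance of order $\ell$ from the origin, so that $\Phi$ does not contribute. Since $\phi$ is radial, $\nabla\phi(\xi_j)\cdot u_j=0$. Each label therefore contributes $O(\ell^{-3}\fs_j)$ to the first quantity and $O(\ell^{-4})$ to the second.
\end{proof}

Finally, we express Lemma \ref{lm:LZ} in terms of the form $(\cdot,\cdot)$.

\begin{lemma}\label{lm:exp}
Fix $K,\eps>0$. Let $b^\pm$ be deterministic smooth real fields such that $|\nabla^nb^\pm|\le K(L^\eps+\dist(\cdot,\bar\cC))^{-1-n}$ for $n=0,1$, where $\bar\cC$ consists of at most four points. Then, for large $L$,
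\[
\E\exp\Big(\sum_\pm\big[J^\pm(b^\pm)-\tfrac14(b^\pm,b^\pm)\big]\Big)\le2 .
\]
\end{lemma}
\begin{proof}
The difference between $\sum_j\int_0^\tau|b^\pm(\omega_j^\pm)|^2dt$ and $\frac14(b^\pm,b^\pm)$ is $O(L^{-\eps}\Xi_L(0)^{c_0})$. By Lemma \ref{lm:LZ}, the event $\{\Xi_L(0)^{c_0}\le L^{\eps/2}\}$ therefore contributes at most $1+o(1)$. Its complement has probability $O(L^{-n})$ for every $n$, by Lemma \ref{lm:Xi}. It suffices to show that $\E\exp(2\sum_\pm J^\pm(b^\pm))\le L^C$. By Lemma \ref{lm:LZ} and the Cauchy-Schwarz inequality, the logarithm of this expectation is at most $\Gamma(C\sum_\pm|b^\pm|^2)$. We bound the argument of $\Gamma$ by $C\sum\ell^{-2}\1_{B(x,2\ell)}$, summed over $x\in\bar\cC$ and dyadic $\ell\in[L^\eps,L]$. Convexity and (\ref{eq:number}) give the bound $C\log L$.
\end{proof}

\section{Vortex cores}

The approximation (\ref{eq:heur}) fails for fields which vary on the microscopic scale. We therefore put the vortices in large holes of $X$. Such holes are rare, and we have to show that the estimates of Section \ref{sec:local} remain true around them.

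Let $r,p\geq1$. From now on, a scale is a number $\ell=2^kr\le L$ with $k\ge0$ an integer. We call $x\in\Lambda$ a \emph{core} of the configuration $X$ if
\begin{itemize}
\item[(C1)] $N_0(B(x,4r))=0$, and $N_0(B(x,s))\le C_0s^2$ for all $s>0$;
\item[(C2)] $\E_X\,\Xi_\ell(x)^p\le\ell^3$ for all scales $\ell$;
\item[(C3)] $\E_X|R(\alpha_{x,\ell})|\le\ell^{-1/4}$ for all scales $\ell\le L/100$.
\end{itemize}
The constant $C_0$ is determined by (\ref{eq:number}), and does not depend on $r$ or $p$.

\begin{proposition}\label{prop:cores}
For every $p$ and all large $r$ there is an integer $r_1$ such that, for large $L$ and every $\bar x\in\Lambda$, the set $Q(\bar x)=\bar x+\{1,\dots,r_1\}^2$ contains a core with probability at least $1-C_pr^{-1/8}$.
\end{proposition}
\begin{proof}
{\it Step 1.} We dig a hole with a slowly varying potential. Let $r_2=re^{r^6}$. By interpolating in $\log|y|$, we find a radial $\phi\ge0$ which equals $r^3$ on $B(0,4r)$, vanishes outside $B(0,r_2)$, and satisfies $|\nabla^n\phi(y)|\le Cr^{-3}|y|^{-n}$ for $n=1,2$. With $Q=Q(\bar x)$, set
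\[
m_x=e^{-\beta N_0(\phi(\cdot-x))},\qquad\bar m=r_1^{-2}\sum_{x\in Q}m_x .
\]
By Jensen's inequality, $\E\log(1/\bar m)\le C\int\phi$. Hence there is $\kappa=\kappa(r)\in(0,1/2)$, independent of $r_1$, such that $\bP(\bar m<\kappa)\le1/r$. We choose $M\ge\max(1/\kappa,10r_2)$ large depending on $r$, and then $r_1$ large depending on $M$. For $x\in Q$, define
\[
\bar m_x=r_1^{-2}\sum_{x'\in Q,\ |x'-x|>M+r_2}m_{x'},\qquad g_x=\frac{m_x}{\bar m_x+\kappa},
\]
and let $\bP_{(x)}$ be the probability measure proportional to $g_x\bP$. We will show that
\begin{equation}\label{eq:notcore}
\bP_{(x)}(x\text{ is not a core})\le C_pr^{-1/8}.
\end{equation}
This suffices. Indeed, $0\le\bar m-\bar m_x\le\kappa$ for large $r_1$. Therefore $r_1^{-2}\sum_xg_x$ is always at most $2$, and it is at least $1/2$ when $\bar m\ge\kappa$. It follows that
\[
\bP(Q\text{ contains no core},\ \bar m\ge\kappa)\le2r_1^{-2}\sum_{x\in Q}\E\big[g_x\1_{\{x\text{ is not a core}\}}\big]\le4C_pr^{-1/8}.
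\]

{\it Step 2.} We translate $x$ to the origin and compare $\bP_{(0)}$ with a Gibbs measure. We have $g_0=e^{-\beta\cV(X)}$, where $\cV$ is built from $\phi$ and $\Phi=\beta^{-1}\log(\bar m_0+\kappa)$. The first two derivatives of $\Phi$ are bounded by $C(r)r_1^{-2}$, so that $\cV$ is admissible with radius $M$. Moreover,
\[
\frac{d\bP_{(0)}}{d\bP^\cV}=\frac{e^{G}}{\E^\cV e^{G}},\qquad G=\int_0^\beta\big(\cV(X_t)-\cV(X)\big)dt .
\]
By stationarity $\E^\cV G=0$, so the denominator is at least $1$. By (\ref{eq:LZ3}) and the Cauchy-Schwarz inequality,
\[
\big(\E^\cV e^{2G}\big)^2\le\E^\cV\exp\Big(16\beta^2\int_0^\beta|\nabla\cV(X_t)|^2dt\Big)\le e^{\Gamma(f)},
\]
where
\[
f=Cr^{-6}\sum_{\text{scales }\ell\le r_2}\ell^{-2}\1_{B(0,2\ell)}+C(r)\,r_1^{-4}\,\1_{B(0,3r_1)} .
\]
The sum has $O(r^6)$ terms. Convexity and (\ref{eq:number}) give $\Gamma(f)\le C+C(r)r_1^{-4}(r_1^2+\log M)\le C$; for the last disc we removed $\Phi$. Consequently, for every $F\geq0$,
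\begin{equation}\label{eq:transfer}
\E_{(0)}F\le C\,(\E^\cV F^2)^{1/2},\qquad\E_{(0)}F\le C(r)\,\E F .
\end{equation}
The second bound holds because $g_0\le1/\kappa$ and $\E g_0\ge\frac12e^{-C\int\phi}$. Its constant does not depend on $M$ or $r_1$.

{\it Step 3.} Jensen's inequality and (\ref{eq:number}) give $\beta r^3\,\E^\cV N_0(B(0,4r))\le Cr^2$. By (\ref{eq:transfer}), the disc $B(0,4r)$ is empty with $\bP_{(0)}$-probability at least $1-Cr^{-1/2}$. Since $g_0$ depends only on $X$, the measures $\bP_{(0)}$ and $\bP$ have the same conditional laws given $X$. For a scale $\ell\le\sqrt M$, we combine Markov's inequality, the first bound in (\ref{eq:transfer}) and Lemmas \ref{lm:number} to \ref{lm:R}. They show that the conditions $N_0(B(0,2\ell))\le C_0\ell^2$, (C2) and (C3) fail at scale $\ell$ with $\bP_{(0)}$-probability at most $C_p\ell^{-1/8}$. For $\ell>\sqrt M$, the second bound in (\ref{eq:transfer}) gives $C(r)C_p\ell^{-1/8}$ instead. Summing over the scales and taking $M$ large proves (\ref{eq:notcore}).
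\end{proof}

\section{Gaussian integration}\label{sec:gauss}

Fix $X$ and a set $\cC$ of at most four cores, and let $d=\dist(\cdot,\cC)$. We call a complex field $A$ \emph{$K$-regular} if $|\nabla^nA|\le K(r+d)^{-1-n}$ for $n\le5$. For such fields, $(A,A)$ can be of order $\log L$. The next proposition thus computes an oscillatory expectation which may be as small as a power of $L$.

\begin{proposition}\label{prop:gauss}
Given $K\geq1$ and $q>1$, there are $p$ and $C$ such that the following holds for all large $r$. Let $A,B$ be $K$-regular, and set
\[
b=\re(B-A),\qquad\chi=2iJ^+(B)-2iJ^-(A).
\]
Then
\begin{equation}\label{eq:gauss1}
e^{(b,b)/2}\,|\E_Xe^\chi|\le C\,\big(\E_X|e^\chi|^q\big)^{1/q}.
\end{equation}
If $A$ and $B$ are real, then
\begin{equation}\label{eq:gauss2}
\big|e^{(b,b)/2}\,\E_Xe^\chi-\E_Xe^{iJ(A+B)}\big|\le Cr^{-1/8}+\E_X|R(b)| .
\end{equation}
With $\bP_X$-probability at least $1-C/r$, no strand and no midpoint meets $\{d\le2r\}$.
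\end{proposition}
\begin{proof}
The last claim follows from (C2). Indeed, all strands start in $\{d\ge4r\}$, so its failure forces $\Xi_r(x)\ge cr$ for some $x\in\cC$.

{\it Step 1. One variable for each scale.} Let $\delta=1/(4c_0+8)$. For a scale $\ell$, put $h=\ell^\delta$ and $\Xi_\ell=\max_{x\in\cC}\Xi_\ell(x)$, and let
\[
E_\ell=\{\ell\le d<2\ell\},\qquad E_\ell^-=\{\ell+h^2\le d<2\ell-h^2\}.
\]
We say that $j$ is mobile at scale $\ell$ if $\xi_j\in E_\ell^-$, $\fs_j^0\le h$ and $|\eta_j|\le h$. We condition on $\cD$, on the set of mobile labels, and on $\eta_j$ for all other labels. Mobile strands of different scales cannot interact. The groups of mobile $\eta_j$ belonging to different scales are therefore conditionally independent, and $\chi$ is a sum of functions of the individual groups.

Define $u_\ell\in\R^{2N}$ by $(u_\ell)_j=b(\xi_j)$ if $j$ is mobile at scale $\ell$, and $(u_\ell)_j=0$ otherwise. We call $\ell$ active if $|u_\ell|^2\ge\ell^{-1/4}$. At an active scale, we condition further on the component of the group orthogonal to $u_\ell$. This leaves the single variable $t_\ell=\eta\cdot u_\ell/|u_\ell|$, which ranges over an interval. At the other scales we condition on the whole group. Let $\cG$ be the resulting $\sigma$-algebra. Given $\cG$, the variables $t_\ell$ are independent.

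We call a scale bad if $\bP(\Xi_\ell>h/4\mid\cG)>1/2$, and good otherwise. By (C2),
\begin{equation}\label{eq:bad}
\bP_X(\ell\text{ is bad})\le C_p\,\ell^{3-\delta p}.
\end{equation}
Let $(b,b)_\ell$ be the contribution of $X\cap E_\ell$ to $(b,b)$. By (C1), $(b,b)=\sum_\ell(b,b)_\ell$ and $(b,b)_\ell\le C$.

{\it Step 2. Integration at a good scale.} If $\ell$ is good, some configuration compatible with the conditioning has $\Xi_\ell\le h/4$. Hence every $j$ with $\xi_j\in E_\ell^-$ is mobile, and $\Xi_\ell\le3h$ when $t_\ell$ varies from this configuration over its whole interval. Comparing midpoints with starting points, and counting those near the boundary of $E_\ell$, we find
\begin{equation}\label{eq:var}
(b,b)_\ell=4\tau|u_\ell|^2+O(\ell^{-1}h^{c_0+2})=4\tau|u_\ell|^2+O(\ell^{-3/4}).
\end{equation}

Suppose that $\ell$ is also active, and write the conditional density of $t_\ell$ as $e^{-V(t)}$. By (\ref{eq:Hess2}),
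\[
V'=S(u_\ell)/|u_\ell|,\qquad V''=1/\tau+O(\ell^{-1/2}).
\]
At an endpoint of the interval, some mobile $\eta_j$ has modulus $h$. If $\Xi_\ell\le h/4$, all of them have modulus at most $h/2$. Since the components of $u_\ell/|u_\ell|$ are $O(\ell^{-7/8})$, at least half of the mass lies at distance greater than $\ell^{1/2}$ from the endpoints. By uniform convexity, the minimizer $t_\ell^*$ of $V$ is at distance at least $\ell^{1/2}/2$ from them.

Mobile strands stay well inside $B(\xi_j,\ell/2)$, where $A$ and $B$ satisfy the bounds required in (\ref{eq:grad}). As a function of $t=t_\ell$, we thus have
\begin{equation}\label{eq:lin}
\chi(t)-\chi(t_\ell^*)=(2i|u_\ell|+\gamma_\ell)(t-t_\ell^*)+O(\ell^{-1/2}|t-t_\ell^*|).
\end{equation}
Here $\gamma_\ell$ is real, it vanishes for real $A,B$, and $|\gamma_\ell|+|u_\ell|\le C$ by (C1). Comparison with a Gaussian integral gives
\begin{equation}\label{eq:1d}
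\begin{split}
\int e^{\chi-V}dt&=e^{\chi(t_\ell^*)}\,e^{\tau(2i|u_\ell|+\gamma_\ell)^2/2}\big(1+O(\ell^{-1/2})\big),\\
\int|e^{\chi}|\,e^{-V}dt&=|e^{\chi(t_\ell^*)}|\,e^{\tau\gamma_\ell^2/2}\big(1+O(\ell^{-1/2})\big).
\end{split}
\end{equation}
By (\ref{eq:var}), the ratio of their moduli is $e^{-(b,b)_\ell/2}(1+O(\ell^{-1/2}))$. At a good scale which is not active, $(b,b)_\ell\le C\ell^{-1/4}$.

{\it Step 3. The modulus.} At bad scales we only use $(b,b)_\ell\le C$. Multiplying over all scales, we obtain
\[
e^{(b,b)/2}\,\big|\E[e^\chi\mid\cG]\big|\le\Theta\;\E\big[|e^\chi|\mid\cG\big],\qquad\Theta=Ce^{C\#\{\text{bad scales}\}}.
\]
If $\ell$ is the largest bad scale, then $\Theta\le C\ell^C$, with an exponent independent of $p$. Let $q'$ be conjugate to $q$. For $p$ large enough, (\ref{eq:bad}) gives
\[
\E_X\big[\Theta^{q'}\1_{\{\text{some scale is bad}\}}\big]\le C/r .
\]
H\"older's inequality now proves (\ref{eq:gauss1}).

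{\it Step 4. The phase.} Let $A,B$ be real, so that $\chi=iJ(A+B)+iD(b)$. By Step 3, we may assume that all scales are good. Let $\chi^*$ be the value of $\chi$ when $t_\ell=t_\ell^*$ at all active scales. From (\ref{eq:var}) and (\ref{eq:1d}),
\[
e^{(b,b)/2}\,\E[e^\chi\mid\cG]=e^{\chi^*}\big(1+O(r^{-1/4})\big).
\]
The bound on $V''$ gives $2\tau S(u_\ell)=2|u_\ell|(t_\ell-t_\ell^*)(1+O(\ell^{-1/2}))$. With (\ref{eq:lin}), we conclude that
\[
\chi^*=iJ(A+B)+iR(b)+2i\tau S(w)+\sum_{\ell\text{ active}}O(\ell^{-1/2}|t_\ell-t_\ell^*|),
\]
where $w=u(b)-\sum_{\ell\text{ active}}u_\ell$. The sum of the errors has expectation $O(r^{-1/2})$.

It remains to bound $S(w)$. Define the $\cD$-measurable vector $w_\ell$ as the restriction of $u(b)$ to the labels with $\xi_j\in E_\ell\setminus E_\ell^-$ if $\sum_{\xi_j\in E_\ell^-}|b(\xi_j)|^2\ge\ell^{-1/4}$, and to the labels with $\xi_j\in E_\ell$ otherwise. If all scales are good and no midpoint lies in $\{d\le2r\}$, then $w=\sum_\ell w_\ell$. By (\ref{eq:IBP}), (\ref{eq:Hess2}) and (C2),
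\[
\E_XS(w_\ell)^2\le C\ell^{-1/4}+C\ell^{-1}h^2\,\E_X\Xi_\ell^{c_0}\le C\ell^{-1/4}.
\]
Summing the square roots over the scales proves (\ref{eq:gauss2}).
\end{proof}

We will apply (\ref{eq:gauss1}) in the following form. Suppose that, on an event $\cE$ determined by $X$, we are given cores and $K$-regular fields $A,B$, all depending on $X$. Suppose also that $\im A$ and $\im B$ are deterministic and satisfy the assumptions of Lemma \ref{lm:exp}. Set $\mathcal I=(\im A,\im A)+(\im B,\im B)$. Since
\[
\re\big[(A,A)+(B,B)\big]=(b,b)+2(\re A,\re B)-\mathcal I,
\]
and since Lemma \ref{lm:exp} gives $\E\,|e^\chi|^qe^{-q^2\mathcal I}\le2$, we obtain
\begin{equation}\label{eq:upper}
\big|\E\,\1_\cE\,e_A^-e_B^+\big|\le C\exp\Big(\sup_\cE\,(\re A,\re B)+(q-\tfrac12)\sup_\cE\mathcal I\Big).
\end{equation}

\section{Vortex pairs}\label{sec:pairs}

The assumption $\rho\lambda^2<4$ allows us to fix $\rho_1>\rho$ such that
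\[
\gamma:=2\pi\beta\rho_1<2 .
\]
A small $\eps\in(0,1/4)$ will be fixed in Proposition \ref{prop:near}. It determines the event $\cX$ and the numbers $q=1+\eps/4$ and $T=(40/\eps)^{1/2}$. All fields below are $K$-regular, with $K$ depending only on $T$, and we take $p$ from Proposition \ref{prop:gauss}. There are three further large parameters, $n_0$, $k_0$ and $r$, which are chosen in this order, and $L$ is large depending on all of them. Constants may now depend on $\eps$. They are independent of $k_0$ and $r$, and any dependence on $n_0$ is displayed.

Let $s\le L/100$ and $z\in\Lambda$. For $x,y$ within distance $s/8$ of $z+(0,s/2)$ and $z-(0,s/2)$, respectively, and for $\ell\le s/100$, define in local coordinates
\[
a^\ell_{x,y}=\psi_{x,\ell}\,\alpha_x-\psi_{y,\ell}\,\alpha_y-\nabla\Big[\psi_{z,s}\operatorname{Arg}\frac{\cdot-x}{\cdot-y}\Big].
\]
Here $\R^2$ is identified with $\mathbb C$, and the argument is smooth away from the segment $[x,y]$. This field is supported in $B(z,2s)$. Outside $B(x,2\ell)\cup B(y,2\ell)$, it is the gradient of a function with values in $\R/2\pi\Z$. Hence
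\begin{equation}\label{eq:integer}
e^{iJ(a^\ell_{x,y})}=1\qquad\text{if no strand meets }B(x,2\ell)\cup B(y,2\ell).
\end{equation}
Integrating its curl against linear functions, we find
\begin{equation}\label{eq:mean}
\int a^\ell_{x,y}=2\pi\,(x_2-y_2,\ y_1-x_1).
\end{equation}

A \emph{pair} of size $s$ is a triple $(z,\bar x,\bar y)$, with $\bar x$ and $\bar y$ within distance $s/10$ of $z+(0,s/2)$ and $z-(0,s/2)$. We use the sizes $s=2^{-k}L/100$, for $1\le k\le k_0$. Let $\cE$ be the event that $\cX$ holds and that both $Q(\bar x)$ and $Q(\bar y)$ contain a core. On $\cE$, let $x$ and $y$ be the first such cores in lexicographic order. We set
\[
a=a^r_{x,y},\qquad\bar a=a^{L^\eps}_{\bar x,\bar y}.
\]
The field $\bar a$ is deterministic. By (C1) and the definition of $\cX$, we have on $\cE$
\begin{equation}\label{eq:abar}
N_0(|a|)+N_0(|\bar a|)\le Cs,\qquad N_0(|a-\bar a|)\le CL^\eps+Cr_1\log L .
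\end{equation}

For two pairs with cores at distance $\varrho$, the factor $e^{(a,a')}$ can be as large as $(s/\varrho)^{2\gamma}$. This is integrable only if $\gamma<1$. To reach all $\gamma<2$, we truncate the exponential $e_a$. The truncation is written as a contour integral over the strength of the vortex. For a measure $\nu$ on $\mathbb C$ and a given $\sigma>0$, let
\[
\|\nu\|=\int e^{(q-1/2)\sigma^2(\im\zeta)^2}\,|d\nu(\zeta)| .
\]

\begin{lemma}\label{lm:contour}
Let $\nu$ be the measure on the segment $[-iT,iT]$ given by
\[
d\nu=\frac{2\sinh(\eps\sigma^2\zeta)}\zeta\;e^{(1+\eps)\sigma^2\zeta^2/2}\,\frac{d\zeta}{2\pi i}.
\]
It is real and even. On entire functions it acts in the same way as $\delta_0+\nu'$, and in the same way as $\nu''$, where $\nu',\nu''$ are supported in $\{|\re\zeta|\le1,\ |\im\zeta|\le T\}$ and
\[
\|\nu'\|\le Ce^{-\eps^2\sigma^2/4},\qquad\big\|e^{7\sigma^2(1+\re\zeta)}\nu''\big\|\le Ce^{(1+3\eps)\sigma^2/2}.
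\]
\end{lemma}
\begin{proof}
We deform the contour, keeping its endpoints fixed. To get $\nu''$, we move it to the line $\re\zeta=-1$. To get $\nu'$, we let it pass to the right of $0$ and split the hyperbolic sine. We move the term containing $e^{-\eps\sigma^2\zeta}$ to $\re\zeta=\eps/2$. We move the term containing $e^{\eps\sigma^2\zeta}$ to $\re\zeta=-\eps/2$, which produces the residue $\delta_0$. With $\zeta=\zeta_1+i\zeta_2$, each term, multiplied by the weight in $\|\cdot\|$, has modulus
\[
(2\pi|\zeta|)^{-1}\exp\Big(\sigma^2\Big[\frac{1+\eps}2\,\zeta_1^2\pm\eps\zeta_1-\frac\eps4\,\zeta_2^2\Big]\Big).
\]
This gives the stated bounds on the vertical segments. On the horizontal ones we have $\eps\zeta_2^2/4=10$. They contribute at most $Ce^{-\sigma^2}$, even with an additional factor $e^{7\sigma^2}$.
\end{proof}

Given a pair, let $n_i=(1+\eps)^in_0$ and $\ell_i=se^{-n_i}$. For every $i\geq0$ with $\ell_{i+1}\ge L^\eps$, we introduce two deterministic fields, which we call windows:
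\[
w_{\bar x,i}=(\psi_{\bar x,\ell_{i+1}}-\psi_{\bar x,\ell_i})\,\alpha_{\bar x},\qquad w_{\bar y,i}=-(\psi_{\bar y,\ell_{i+1}}-\psi_{\bar y,\ell_i})\,\alpha_{\bar y}.
\]
On $\cX$, summation by parts gives
\begin{equation}\label{eq:sigma}
2\beta\sum_{y\in X,\ \ell_{i+1}\le|y-\bar x|\le2\ell_i}|y-\bar x|^{-2}\le2\gamma(\eps n_i+2)=:\sigma_i^2 ,
\end{equation}
and likewise for $\bar y$. To each window we attach a complex variable $\zeta$ and the measure $\nu_i$ of Lemma \ref{lm:contour}, with $\sigma=\sigma_i$. Let $\boldsymbol\nu$ be the product of these measures, and let $w$ be the linear combination of the windows with coefficients $\zeta$. The cutoffs in the windows are non-negative and their sum is at most $1$. Thus (\ref{eq:sigma}) and Lemma \ref{lm:contour} imply
\begin{equation}\label{eq:imw}
(\im w,\im w)\le\sum_{\text{windows}}\sigma_i^2(\im\zeta)^2,\qquad\sum_{i\ge i_1}\|\nu_i'\|\le Ce^{-cn_{i_1}}.
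\end{equation}
The functional associated with the pair is
\begin{equation}\label{eq:F}
F=\frac{\1_\cE}2\int\big(e_{a+w}-e_{-a-w}\big)\,d\boldsymbol\nu=\frac{\1_\cE}2\int\big(e_{a+w}-e_{-a+w}\big)\,d\boldsymbol\nu .
\end{equation}
Since the $\nu_i$ are real and even, $\overline{F(\omega^-)}$ is given by the same formulas with $e^-$ in place of $e$. The integrands are entire in each $\zeta$. In every scalar product we may therefore choose, window by window, between $\nu_i$, $\delta_0+\nu_i'$ and $\nu_i''$.

In the next two propositions, $F$ and $F'$ belong to pairs of sizes $s\le s'$, and primes refer to the second pair.

\begin{proposition}\label{prop:near}
If $\eps$ is small enough, there is $\gamma_1<2$ such that
\[
|\langle F,F'\rangle|\le C(n_0)\prod_{o\in\{\bar x,\bar y\}}\Big(1+\frac s{\dist(o,\{\bar x',\bar y'\})}\Big)^{\gamma_1}.
\]
\end{proposition}
\begin{proof}
We use the first formula in (\ref{eq:F}), and apply (\ref{eq:upper}) with $A=\pm(a+w)$ and $B=\pm(a'+w')$. For all windows of $F'$ we choose $\delta_0+\nu_i'$. Let
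\[
\varrho=\max\big(L^\eps,\dist(\bar x,\{\bar x',\bar y'\})\big).
\]
Around $\bar x$ we choose $\nu_i''$ if $\ell_{i+1}\ge4\varrho$, say for $0\le i<k$, and $\delta_0+\nu_i'$ for the other windows. We do the same around $\bar y$. Since $|\re\zeta|\le1$, we have
\[
|\re A|\le\frac3{|\cdot-x|}+\frac3{|\cdot-y|}+\frac Cs,\qquad|\re B|\le\frac3{|\cdot-x'|}+\frac3{|\cdot-y'|}+\frac Cs,
\]
with an absolute constant $C$.

We estimate $(\re A,\re B)$. The points of $X$ at distance at least $\ell_0$ from $\bar x$ and $\bar y$ contribute at most $C(n_0)$, by (C1). It suffices to treat $B(\bar x,\ell_0)$. In the region $2\ell_k\le|\cdot-\bar x|\le\ell_0$ we have $|\re B|\le7/|\cdot-\bar x|$, and
\[
\pm\re A=\sum_{i<k}(1+\re\zeta_i)\,w_{\bar x,i}+O\big(s^{-1}+r_1|\cdot-\bar x|^{-2}\big).
\]
By (\ref{eq:sigma}), this region contributes at most $C+7\sum_{i<k}\sigma_i^2(1+\re\zeta_i)$. By (C1), the disc $B(\bar x,2\ell_k)$ contributes at most
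\[
C_1+C_1\log_+\frac{\ell_k}{1+\dist(x,\{x',y'\})},
\]
where $C_1$ depends only on $\beta$ and $C_0$. Since $\ell_{k+1}<4\varrho$, we have $\log(\ell_k/4\varrho)\le\eps\log(1+s/\varrho)$. Replacing $\varrho$ by $1+\dist(x,\{x',y'\})$ costs a constant if $\varrho>L^\eps$, and at most $\eps\log L\le2\eps\log(s/\varrho)$ if $\varrho=L^\eps$. The disc therefore contributes at most $C+3C_1\eps\log(1+s/\varrho)$.

We insert these bounds and (\ref{eq:imw}) in (\ref{eq:upper}), and integrate over all $\zeta$. The windows carrying $\delta_0+\nu_i'$ give a bounded product. By Lemma \ref{lm:contour}, the others give
\[
\prod_{i<k}Ce^{(1+3\eps)\sigma_i^2/2}\le C^k\,e^{(1+3\eps)\gamma(n_k-n_0)}\le C\,(1+s/\varrho)^{(1+3\eps)\gamma+\eps}.
\]
Here we used that, if $k\geq1$, then $n_k\le\log(s/\varrho)$ and $k\le C\log n_k$. This proves the claim with $\gamma_1=(1+3\eps)\gamma+(1+3C_1)\eps$. Since $\gamma<2$, we can fix $\eps$ so that $\gamma_1<2$.
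\end{proof}

From now on, $o(1)$ denotes a quantity which tends to zero when first $L\to\infty$ and then $r\to\infty$, for fixed $n_0$ and $k_0$, uniformly in the pairs. Recall that $I=2iJ^+(A_0)$.

\begin{proposition}\label{prop:far}
Suppose that $\varrho=\dist(z,\{\bar x',\bar y'\})\ge10s$. Then
\begin{equation}\label{eq:far}
\langle F,F'\rangle=\E\,\1_\cX(\bar a,\bar a')+\1_{\{\varrho\le5s'\}}\,O\Big(e^{-cn_0}\frac s\varrho+\frac{s^2}{\varrho^2}\Big)+o(1).
\end{equation}
Moreover, for every pair,
\begin{equation}\label{eq:IF}
\langle I,F\rangle=\E\,\1_\cX(A_0,\bar a)+O(e^{-cn_0}s/L)+o(1).
\end{equation}
\end{proposition}
\begin{proof}
We use the second formula in (\ref{eq:F}), so that $A=\pm a+w$ and $B=\pm a'+w'$. If all $|\zeta|\le2T$, then $N_0(|A|)\le Cs$, and $|B|\le C/\varrho$ on the support of $A$. The supports are disjoint if $\varrho>5s'$. Hence
\begin{equation}\label{eq:AB}
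|(A,B)|\le C\,(s/\varrho)\,\1_{\{\varrho\le5s'\}},
\end{equation}
and the same bound holds for real and imaginary parts. By (\ref{eq:upper}) and (\ref{eq:imw}), replacing $\nu_i$ by $\delta_0$ for all $i\ge i_1$ changes $\langle F,F'\rangle$ by $O(e^{-cn_{i_1}})$. We may therefore keep only the windows with $i<i_1$, for a fixed $i_1$ which tends to infinity at the end.

Suppose first that the remaining $\zeta$ are real. Then $b=B-A$ is the sum of the fields $\pm\alpha_{o,\ell}$, over the four cores $o$ and the scales $\ell\le L/100$, and of a field $b_\infty$ with $|\nabla^nb_\infty|\le C(n_0,k_0,i_1)L^{-1-n}$. As $X$ varies, $b_\infty$ takes at most $r_1^8$ values. By (C3) and Lemma \ref{lm:R},
\[
\E\,\1_{\cE\cap\cE'}|R(b)|\le Cr^{-1/4}+C(n_0,k_0,i_1)\,r_1^8\,L^{-3/8}=o(1).
\]
From (\ref{eq:gauss2}), (\ref{eq:integer}) and the last claim of Proposition \ref{prop:gauss}, we conclude that
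\begin{equation}\label{eq:exact}
\E\,\1_{\cE\cap\cE'}\,e_A^-e_B^+-\E\,\1_{\cE\cap\cE'}\,e^{(A,B)+iJ(w+w')}=o(1).
\end{equation}
The left side is an entire function of finitely many $\zeta$. By (\ref{eq:upper}) and Lemma \ref{lm:exp}, it is bounded on the polydisc of radius $2T$, uniformly in $r$, $L$ and the pairs. By Montel's theorem, (\ref{eq:exact}) holds uniformly on the polydisc of radius $T$. Thus
\[
\langle F,F'\rangle=\E\,\1_{\cE\cap\cE'}\iint e^{iJ(w+w')}\;\frac14\sum_{\kappa,\kappa'=\pm1}\kappa\kappa'\,e^{(\kappa a+w,\,\kappa'a'+w')}\;d\boldsymbol\nu\,d\boldsymbol\nu+o(1).
\]
The flux enters all four terms through the same factor. By (\ref{eq:AB}) and Taylor's formula, the signed average of the exponentials is $(a,a')+\1_{\{\varrho\le5s'\}}O(s^2/\varrho^2)$.

We evaluate the integral with $\delta_0+\nu_i'$ in every window. By Lemma \ref{lm:exp}, (\ref{eq:imw}) and (\ref{eq:AB}),
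\[
\E\,\1_{\cE\cap\cE'}|e^{iJ(w+w')}|\le C\exp\Big(\frac12\sum_{\text{windows}}\sigma_i^2(\im\zeta)^2\Big).
\]
The terms containing at least one $\nu_i'$ have total norm $O(e^{-cn_0})$, uniformly in $i_1$. This proves (\ref{eq:far}) with the main term $\E\,\1_{\cE\cap\cE'}(a,a')$. By (\ref{eq:abar}), and since $|a'-\bar a'|\le Cr_1/s^2$ on $B(z,2s)$, we can replace $a,a'$ by $\bar a,\bar a'$ with an error $o(1)$. By Proposition \ref{prop:cores}, we can then replace $\cE\cap\cE'$ by $\cX$, because $(\bar a,\bar a')$ is bounded on $\cX$.

To prove (\ref{eq:IF}), we repeat the argument with $A=hA_0$ and $B=\pm a+w$, treating $h$ as one more complex variable. In (\ref{eq:exact}) the exponent becomes $h(A_0,\pm a+w)+iJ(hA_0+w)$. By Cauchy's formula we may differentiate at $h=0$. The part of the derivative which is odd in the sign of $a$ is $(A_0,a)\,e^{iJ(w)}$. Since $|(A_0,a)|\le Cs/L$, we conclude as before.
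\end{proof}

\section{Proof of Theorem \ref{thm:main}}

For each size $s$, define
\[
G_s=\frac1{2\pi sL}\int_\Lambda dz\;\operatorname*{Av}_{\bar x,\bar y}F ,
\]
where $\bar x$ and $\bar y$ are averaged independently and uniformly over their discs. By (\ref{eq:mean}) and translation covariance, the same superposition of the fields $\bar a$ is constant:
\begin{equation}\label{eq:super}
\frac1{2\pi sL}\int_\Lambda dz\;\operatorname*{Av}_{\bar x,\bar y}\bar a=A_0 .
\end{equation}
Let $m=\E(A_0,A_0)=2\beta\,\E N/L^2$. By Lemma \ref{lm:number}, $\E\,\1_\cX(A_0,A_0)=m+o(1)$. Since $L/s$ is bounded for fixed $k_0$, (\ref{eq:IF}) and (\ref{eq:super}) give
\begin{equation}\label{eq:IG}
\langle I,G_s\rangle=m+O(e^{-cn_0})+o(1).
\end{equation}

Next, let $s\le s'$. We split the integral defining $\langle G_s,G_{s'}\rangle$ according to the value of $\varrho=\dist(z,\{\bar x',\bar y'\})$. For a fixed second pair, the set of $z$ with $\varrho<10s$ has area $O(s^2)$. Since $\gamma_1<2$, the bound of Proposition \ref{prop:near} has average at most $C(n_0)$ over $\bar x$ and $\bar y$. This region thus contributes at most $C(n_0)s/s'$. The same is true with $\E\,\1_\cX(\bar a,\bar a')$ in place of $\langle F,F'\rangle$, because on $\cX$
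\[
|(\bar a,\bar a')|\le C+C\sum_{o\in\{\bar x,\bar y\}}\log\Big(1+\frac s{\dist(o,\{\bar x',\bar y'\})}\Big).
\]
For $\varrho\ge10s$ we use (\ref{eq:far}). The integral over $z$ of its explicit error term is at most $Ce^{-cn_0}ss'+Cs^2\log(1+s'/s)$. With (\ref{eq:super}), we arrive at
\begin{equation}\label{eq:GG}
\big|\langle G_s,G_{s'}\rangle-m\big|\le Ce^{-cn_0}+C(n_0)\,(s/s')^{1/2}+o(1).
\end{equation}

Let $G$ be the average of $G_s$ over the $k_0$ sizes. These form a geometric sequence, so (\ref{eq:GG}) implies
\[
\langle G,G\rangle\le m+Ce^{-cn_0}+C(n_0)/k_0+o(1).
\]
On the other hand, by (\ref{eq:LZ2}),
\[
\langle I,I\rangle=4\,\E\,J^+(A_0)J^-(A_0)=\E D(A_0)^2-\E W_1^2\le m-\E W_1^2 .
\]
Combining these two bounds with (\ref{eq:IG}) and the positivity (\ref{eq:RP}), we find
\[
0\le\langle I-G,I-G\rangle\le-\E W_1^2+Ce^{-cn_0}+C(n_0)/k_0+o(1).
\]
We let $L$, $r$, $k_0$ and $n_0$ tend to infinity, in this order. Since $\E W_1^2$ depends only on $L$, it follows that $\E W_1^2\to0$ as $L\to\infty$. Exchanging the coordinates gives $\E W_2^2\to0$. By (\ref{eq:wind}), $\rho_s(L)\to0$. Finally, since $W\in\Z^2$,
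\[
\sup_\theta\Big|1-\frac{Z_L(\theta)}{Z_L(0)}\Big|\le2\,\bP(W\ne0)\le2\,\E|W|^2\to0 ,
\]
which completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AJ} J. Aru, J. Junnila. Reconstructing the base field from imaginary multiplicative chaos. {\it Bull. London Math. Soc.} {\bf 53} (2021), 861--870.

\bibitem{Be} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. {\it Electron. Commun. Probab.} {\bf 22} (2017), no. 27.

\bibitem{Ber} V. L. Berezinskii. Destruction of long-range order in one-dimensional and two-dimensional systems possessing a continuous symmetry group. II. Quantum systems. {\it Sov. Phys. JETP} {\bf 34} (1972), 610--616.

\bibitem{BR} D. J. Bishop, J. D. Reppy. Study of the superfluid transition in two-dimensional $^4$He films. {\it Phys. Rev. Lett.} {\bf 40} (1978), 1727--1730.

\bibitem{BBCS} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein. Bogoliubov theory in the Gross-Pitaevskii limit. {\it Acta Math.} {\bf 222} (2019), 219--335.

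\bibitem{Bog} N. N. Bogoliubov. On the theory of superfluidity. {\it J. Phys. (USSR)} {\bf 11} (1947), 23--32.

\bibitem{CCS} C. Caraci, S. Cenatiempo, B. Schlein. The excitation spectrum of two-dimensional Bose gases in the Gross-Pitaevskii regime. {\it Ann. Henri Poincar\'e} {\bf 24} (2023), 2877--2928.

\bibitem{DMS} A. Deuchert, S. Mayer, R. Seiringer. The free energy of the two-dimensional dilute Bose gas. I. Lower bound. {\it Forum Math. Sigma} {\bf 8} (2020), e20.

\bibitem{FBJ} M. E. Fisher, M. N. Barber, D. Jasnow. Helicity modulus, superfluidity, and scaling in isotropic systems. {\it Phys. Rev. A} {\bf 8} (1973), 1111--1124.

\bibitem{FH} P. K. Friz, M. Hairer. {\it A Course on Rough Paths}. Second edition, Springer, 2020.

\bibitem{FS} J. Fr\"ohlich, T. Spencer. The Kosterlitz-Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. {\it Comm. Math. Phys.} {\bf 81} (1981), 527--602.

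\bibitem{GS} C. Garban, A. Sep\'ulveda. Statistical reconstruction of the GFF and KT transition. {\it J. Eur. Math. Soc.} {\bf 26} (2024), 639--694.

\bibitem{Gi} J. Ginibre. Some applications of functional integration in statistical mechanics. In {\it Statistical Mechanics and Quantum Field Theory (Les Houches 1970)}, Gordon and Breach, 1971.

\bibitem{HST} C. Hainzl, B. Schlein, A. Triay. Bogoliubov theory in the Gross-Pitaevskii limit: a simplified approach. {\it Forum Math. Sigma} {\bf 10} (2022), e90.

\bibitem{HVR} T. Hazra, N. Verma, M. Randeria. Bounds on the superconducting transition temperature: applications to twisted bilayer graphene and cold atoms. {\it Phys. Rev. X} {\bf 9} (2019), 031049.

\bibitem{Ka} J.-P. Kahane. Sur le chaos multiplicatif. {\it Ann. Sci. Math. Qu\'ebec} {\bf 9} (1985), 105--150.

\bibitem{KT} J. M. Kosterlitz, D. J. Thouless. Ordering, metastability and phase transitions in two-dimensional systems. {\it J. Phys. C} {\bf 6} (1973), 1181--1203.

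\bibitem{La} P. Lammers. A dichotomy theory for height functions. Preprint arXiv:2211.14365.

\bibitem{Le} M. Lewin. Geometric methods for nonlinear many-body quantum systems. {\it J. Funct. Anal.} {\bf 260} (2011), 3535--3595.

\bibitem{LSY} E. H. Lieb, R. Seiringer, J. Yngvason. Superfluidity in dilute trapped Bose gases. {\it Phys. Rev. B} {\bf 66} (2002), 134529.

\bibitem{LZ} T. J. Lyons, W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. {\it Ast\'erisque} {\bf 157--158} (1988), 249--271.

\bibitem{MS} O. A. McBryan, T. Spencer. On the decay of correlations in $SO(n)$-symmetric ferromagnets. {\it Comm. Math. Phys.} {\bf 53} (1977), 299--302.

\bibitem{NNSS} P. T. Nam, T. T. Nguyen, I. Stuhl, Y. Suhov. A refined upper bound on the critical temperature for dilute Bose gases. Preprint arXiv:2611.21916.

\bibitem{NK} D. R. Nelson, J. M. Kosterlitz. Universal jump in the superfluid density of two-dimensional superfluids. {\it Phys. Rev. Lett.} {\bf 39} (1977), 1201--1205.

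\bibitem{OAI} OpenAI. Ground-state condensation in the dilute hard-sphere gas; Bose-Einstein condensation at positive temperature in the dilute hard-sphere gas. Preprints (2026), github.com/openai/math.

\bibitem{PC} E. L. Pollock, D. M. Ceperley. Path-integral computation of superfluid densities. {\it Phys. Rev. B} {\bf 36} (1987), 8343--8352.

\bibitem{Ru} D. Ruelle. {\it Statistical Mechanics: Rigorous Results}. Benjamin, 1969.

\bibitem{SU} R. Seiringer, D. Ueltschi. Rigorous upper bound on the critical temperature of dilute Bose gases. {\it Phys. Rev. B} {\bf 80} (2009), 014502.

\end{thebibliography}
\end{document}
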